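\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ssupp}{SS}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\cone}{cone}
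\DeclareMathOperator{\colim}{colim}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}
\title{Singular support and compact generation on quasi-smooth stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, on a quasi-compact quasi-smooth derived algebraic stack in characteristic zero with affine stabilizers, the category of ind-coherent sheaves with singular support in any conical closed set is compactly generated. Arinkin and Gaitsgory established this for global complete intersections and left the general case open. The proof carries over to stacks an argument of Dey, Ferraro, and Gheibi, in which complexity is reduced by cones and a good open locus is enlarged until it is the whole space. Their step of clearing denominators is replaced by passing to unipotent extensions of the stabilizers. As applications, we realize every conical closed set as the singular support of a coherent complex, and we classify the thick subcategories of coherent complexes that are stable under tensoring with perfect complexes.
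\end{abstract}

\maketitle

\section{Introduction}

Cohomology operators measure how far a complex over a complete intersection is from being perfect. They attach to the complex a cone, its support variety, whose dimension is the complexity \cite{AB}. Arinkin and Gaitsgory \cite{AG} extended this theory to quasi-smooth derived stacks in order to formulate the geometric Langlands conjecture. Such a stack $X$ has a stack of singularities $\Sing X$, and each conical closed subset $Y\subseteq\Sing X$ determines a category $\IndCoh_Y(X)$ of ind-coherent sheaves with \emph{singular support} in $Y$. These categories interpolate between $\QCoh(X)$, for the zero section, and $\IndCoh(X)$, for all of $\Sing X$.

The category $\IndCoh_Y(X)$ is defined by a condition on smooth charts, so it is not clear that it contains enough coherent complexes. The natural setting for this problem is that of the QCA stacks of Drinfeld and Gaitsgory \cite{DG}, that is, quasi-compact stacks in characteristic zero with affine stabilizers. For these, \cite{DG} shows that $\IndCoh(X)$ is compactly generated by $\Coh(X)$. The problem left open in \cite[\S\S8--9]{AG} is whether $\IndCoh_Y(X)$ is compactly generated for every quasi-smooth QCA stack $X$ and every $Y$.

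Arinkin and Gaitsgory gave a positive answer for schemes and for global complete intersections \cite[\S9.2]{AG}. Toda, who met the same problem in categorical Donaldson--Thomas theory, gave a positive answer when the classical truncation of $X$ has a good moduli space \cite{Toda}. For the zero section one is asking about $\QCoh(X)$; this case is raised in \cite[0.3.3]{DG}, and is treated in \cite{BFN,HR17} for large classes of quotient stacks and \'etale local quotient stacks. All these results use a presentation of $X$. The obstacle in general is that, near a point with nonreductive stabilizer, one has neither an ambient smooth stack nor a supply of vector bundles with which to form Koszul complexes on the cohomology operators.

Our main result, Theorem~\ref{thm:main}, solves the problem with no additional hypothesis. For every quasi-smooth QCA stack $X$ and every conical closed subset $Y\subseteq \Sing X$, we prove that
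\[
\IndCoh_Y(X)=\Ind\bigl(\Coh_Y(X)\bigr),
\]
where $\Coh_Y(X)$ consists of the coherent complexes with singular support in $Y$.

The plan of the proof comes from the work of Dey, Ferraro, and Gheibi on quasi-projective dimension \cite[Theorem~3.4 and Corollary~3.5]{DFG}, which builds on a construction of Bergh \cite{Bergh}. Over a Noetherian ring, they choose a self-extension that reduces complexity at one prime, make it global by clearing denominators, and take the cone of a high power. The cone has the homology of two copies of the original complex. Repeating this enlarges the perfect locus, and Noetherian induction ends the process.

On a stack there are too few functions to clear denominators, and a locally defined extension meets obstructions in the cohomology of the stabilizers. We remove these obstructions by extending the stabilizers by vector groups. In characteristic zero, direct image along the resulting gerbes preserves coherence. The cones that reduce complexity can then be formed over one stratum of $X$, as structure sheaves of square-zero extensions. A second cone enlarges the open locus on which the singular support lies in $Y$, while replacing the complex on the old locus by two shifted copies of itself.

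Several ingredients have precedents. Lowen and Van den Bergh \cite{LV} used Chevalley--Eilenberg complexes of nilpotent Lie algebras in place of Koszul complexes to generate deformed schemes. Generating a category with singular support by direct images is modeled on the results for proper maps in \cite[\S7]{AG}. The doubling $P\oplus\Sigma P$ goes back to Thomason and Trobaugh \cite{TT}, and our gluing step is a concrete form of Efimov's observation that a dualizable extension of compactly generated categories is compactly generated \cite{Ef}.

We also obtain a description of the coherent complexes themselves. Every conical closed subset of $\Sing X$ is the singular support of a coherent complex, and singular support gives a bijection
\[
\left\{\begin{array}{c}\text{thick subcategories of }\Coh(X)\\ \text{stable under tensoring with }\Perf(X)\end{array}\right\}
\longleftrightarrow
\left\{\begin{array}{c}\text{unions of conical closed}\\ \text{subsets of }\Sing X\end{array}\right\}.
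\]
These are the analogues, for all quasi-smooth QCA stacks, of the realization theorem of Avramov and Iyengar \cite{AI} and of the classification theorems of Stevenson \cite{St} and Carlson and Iyengar \cite{CI}.

Section~2 fixes notation and states the results that we quote. Section~3 constructs generators over a single stratum, and Section~4 passes from strata to the whole stack. The applications are in Section~5.

\section{Background}

We work over an algebraically closed field $k$ of characteristic zero. Complexes are indexed cohomologically and $\Sigma$ denotes the shift. Categories of complexes are stable $\infty$-categories, and functors, tensor products and fiber products are derived. Representations of a linear algebraic group are rational. A set $\cA$ of objects \emph{generates} a category if zero is the only object $\cF$ with $\RHom(M,\cF)=0$ for all $M\in\cA$.

\subsection*{Stacks}

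A \emph{stack} means a derived algebraic stack $X$, almost of finite type over $k$, which is QCA: it is quasi-compact and quasi-separated, and its geometric points have affine stabilizers. We write $X_\cl$ for its classical truncation, and $\Coh(X)\subseteq\QCoh(X)$ for the complexes with bounded coherent cohomology.

The functor $\RG(X,-)$ on $\QCoh(X)$ preserves colimits. For a morphism $f$ of stacks, $f_*$ preserves colimits and satisfies base change and the projection formula; see \cite[Theorem~1.4.2 and Corollary~1.4.5]{DG}. For a linear algebraic group $G$, the category $\QCoh(BG)$ is the derived category of representations of $G$, and it is generated by the finite-dimensional ones; see \cite[Theorem~A]{HR15} and the discussion following it.

A morphism of classical stacks will be called a \emph{vector gerbe} if, smooth locally on the target, it is a projection $U\times B\mathbb G_a^r\to U$. It is then smooth and surjective. Its direct image preserves $\Coh$, because in characteristic zero the cohomology of $\mathbb G_a^r$ is computed by the Koszul complex of its Lie algebra. A morphism is \emph{projective} if it is representable, proper, and has a relatively ample line bundle.

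\subsection*{Ind-coherent sheaves}

By \cite[Theorem~3.3.5]{DG} one has $\IndCoh(X)=\Ind(\Coh(X))$. This category carries an action of $\QCoh(X)$, and an object that vanishes on a smooth cover is zero. For an open immersion $j\colon U\to X$, the functor $j^*$ has a fully faithful right adjoint $j_*$, and $j_*j^*\cong j_*\OO_U\otimes-$.

For $M,M'\in\Coh(X)$, the internal Hom $\sHom(M,M')$ of $\QCoh(X)$ commutes with smooth pullback. Extending by filtered colimits in the second variable, we obtain $\sHom(M,\cF)\in\QCoh(X)$ for $\cF\in\IndCoh(X)$. It still commutes with smooth pullback, and since $\RG(X,-)$ preserves colimits,
\begin{equation}\label{eq:hom}
\RG(X,\sHom(M,\cF))\cong\RHom(M,\cF).
\end{equation}

\subsection*{Singular support}

A stack $X$ is \emph{quasi-smooth} if its cotangent complex $\LL_X$ is perfect of Tor-amplitude $[-1,1]$. Its structure sheaf is then bounded. Let $\TT_X$ be the dual of $\LL_X$, and set
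\[
\Ob_X=\HH^1(\TT_X),\qquad \Sing X=\Spec_{X_\cl}\Sym\Ob_X .
\]
Pullbacks of the sheaf $\Ob_X$ are always underived. The fiber of $\Sing X$ at a point $x$ is the vector space $\HH^{-1}(\LL_X|_x)$, and a subset is \emph{conical} if it is stable under scaling. For $Y\subseteq \Sing X$ and $S\to X$, we write $Y_S$ for the inverse image of $Y$ over $S$.

A quasi-smooth stack is covered by \emph{charts}. These are smooth morphisms $u\colon S=\Spec R\to X$ with
\[
R=Q[\xi_1,\dots,\xi_c],\qquad |\xi_i|=-1,\qquad d\xi_i=a_i\in Q,
\]
a Koszul complex over a smooth $k$-algebra $Q$. Here $\Sing S=(\Sing X)_S$ is the closed subscheme of $\Spec Q[\chi_1,\dots,\chi_c]$ whose points are the pairs $(z,y)$ such that all $a_i$ and the differential of $\sum y_ia_i$ vanish at $z$. The variables $\chi_i$ act on $\Ext_R(M,M)$ as the cohomology operators, and the \emph{singular support} $\ssupp M$ of $M\in\Coh(S)$ is the support of this module. For $M\in\Coh(X)$, the sets $\ssupp(u^*M)$ descend to a conical closed subset $\ssupp M\subseteq\Sing X$.

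Let $Y\subseteq\Sing X$ be conical and closed, and let $\Coh_Y(X)$ consist of those $M$ with $\ssupp M\subseteq Y$. The category $\IndCoh_Y(X)$ consists of the objects $\cF$ such that, for every chart, $u^*\cF$ is a filtered colimit of objects of $\Coh_{Y_S}(S)$. We use the following facts from \cite[\S4 and \S8.2]{AG}.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $\IndCoh_Y(X)$ is closed under colimits and under the action of $\QCoh(X)$, and it meets $\Coh(X)$ in $\Coh_Y(X)$. Its inclusion in $\IndCoh(X)$ has a right adjoint $\Gamma_Y$, which commutes with restriction to open substacks.
\item\label{S2} If $j\colon U\to X$ is open with complement $Z$, then $\IndCoh_{Y_Z}(X)$ consists of the objects of $\IndCoh_Y(X)$ that vanish on $U$. Thus, for $\cF\in\IndCoh_Y(X)$, the fiber of $\cF\to j_*j^*\cF$ lies in $\IndCoh_{Y_Z}(X)$.
\item\label{S3} If $Y$ is the zero section, there is an equivalence $\IndCoh_Y(X)\simeq\QCoh(X)$ that identifies $\Coh_Y(X)$ with $\Perf(X)$.
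\end{enumerate}

We also need the usual descriptions of the fibers of the singular support; see \cite[Theorem~2.5]{AB} for complete intersection rings, and \cite[\S6]{AG} and \cite[\S\S4--5]{Pol} for Koszul complexes. Let $S$ be a chart and $M\in\Coh(S)$.
\begin{enumerate}[label=(S\arabic*),start=4]
\item\label{S4} Let $\p\in\Spec Q$ contain the $a_i$ and have residue field $\kappa$, so that $\Lambda=R\otimes_Q\kappa$ is an exterior algebra. The fiber of $\ssupp M$ over $\p$ is the support variety of the dg $\Lambda$-module $M\otimes_Q\kappa$, that is, the support of $\Ext_\Lambda(M\otimes_Q\kappa,\kappa)$ over $\kappa[\chi_1,\dots,\chi_c]$.
\item\label{S5} Let $(z,y)$ be a point of $\Sing S$ with values in an algebraically closed field $\kappa$. Let the exterior algebra $\kappa[\xi]$ act on $M\otimes_Q\kappa$ through $\xi\mapsto\sum y_i\xi_i$. Then $(z,y)$ lies in $\ssupp M$ if and only if $(M\otimes_Q\kappa)\otimes_{\kappa[\xi]}\kappa$ has unbounded cohomology.
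\end{enumerate}
For $y=0$, both conditions in \ref{S5} say that $M\otimes_Q\kappa\neq0$.

\subsection*{Thick subcategories}

Carlson and Iyengar \cite[\S4]{CI} proved the following for dg modules $M,M'$ with finite-dimensional cohomology over an exterior algebra $\Lambda$ as in \ref{S4}. If the support variety of $M'$ is contained in that of $M$, then $M'$ lies in the thick subcategory generated by $M$. We record a consequence, obtained by a standard reduction to residue fields; compare \cite{LP}.

\begin{lemma}\label{lem:local}
Let $S$ be a chart, $\cA$ a set of objects of $\Coh(S)$, and $M'\in\Coh(S)$ with $\ssupp M'\subseteq\bigcup_{M\in\cA}\ssupp M$. If $\cF\in\IndCoh(S)$ satisfies $\RHom(M,\cF)=0$ for all $M\in\cA$, then $\RHom(M',\cF)=0$.
\end{lemma}

\begin{proof}
A complex over the Noetherian ring $Q$ is zero if its tensor product with every residue field is zero. So fix $\p\in\Spec Q$ with residue field $\kappa$; we show that $\RHom(M',\cF)\otimes_Q\kappa=0$. We may assume that $\p$ contains the $a_i$, since otherwise $R_\p=0$.

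Write $\cF$ as a filtered colimit of coherent complexes $F_\alpha$. For a dg $R_\p$-module $K$, put $h(K)=\colim\RHom_{R_\p}(K,(F_\alpha)_\p)$. The $Q_\p$-module $\kappa$ is perfect with dual $\Sigma^{-d}\kappa$, where $d=\dim Q_\p$. Therefore
\[
h(M\otimes_Q\kappa)\cong\Sigma^{-d}\RHom(M,\cF)\otimes_Q\kappa\qquad\text{for all }M\in\Coh(S).
\]
The fiber of $\ssupp M'$ over $\p$ has finitely many generic points, so it lies in $\ssupp M$ for a finite direct sum $M$ of objects of $\cA$. By \ref{S4} and the theorem of Carlson and Iyengar, $M'\otimes_Q\kappa$ is in the thick subcategory generated by $M\otimes_Q\kappa$ over $\Lambda$, hence also over $R_\p$. As $h(M\otimes_Q\kappa)=0$, we get $h(M'\otimes_Q\kappa)=0$.
\end{proof}

\section{Reducing complexity over a stratum}

From now on $X$ is a quasi-smooth stack. A \emph{stratum} of $X$ is a reduced closed substack $Z\subseteq X_\cl$ that has a quasi-affine morphism to some $B\GL_r$, and on which $N=\Ob_X|_Z$ is locally free of constant rank. Such a $Z$ has affine diagonal, and $(\Sing X)_Z$ is the total space of $N^\vee$. The goal of this section is to generate $\IndCoh_Y(X)$ when $Y$ lies over a stratum. We begin with the lemma that takes the place of clearing denominators.

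\begin{lemma}\label{lem:lift}
Let $G$ be a linear algebraic group, $\cE$ a bounded complex of representations of $G$, and $s\in\HH^0(\cE)$ an invariant vector. There are a surjection $G'\to G$ of linear algebraic groups, whose kernel is a vector group, and a morphism $k\to\cE$ in $\QCoh(BG')$ that sends $1$ to $s$ on cohomology.
\end{lemma}

\begin{proof}
Let $e\in\cE^0$ be a cycle representing $s$. The vectors $ge-e$ are boundaries and span a finite-dimensional space. Choose a finite-dimensional subrepresentation $V\subseteq\cE^{-1}$ such that $dV$ contains them, and set
\[
G'=\{(v,g)\in V\rtimes G\mid dv=ge-e\}.
\]
This is a closed subgroup, and it maps onto $G$ with kernel $V\cap\ker d$. Define $b\colon G'\to\cE^{-1}$ by $b(v,g)=v$. If $\partial$ denotes the Hochschild differential of $G'$, then
\[
de=0,\qquad \partial e=db,\qquad \partial b=0 .
\]
With the appropriate sign, $e\pm b$ is thus a cocycle of degree zero in the total Hochschild complex of $G'$ with coefficients in $\cE$. That complex computes $\RG(BG',\cE)$, and the class of this cocycle is the required morphism.
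\end{proof}

The next lemma is a variant of Jouanolou's device \cite{Jo}. We divide the affine bundle by a vector group so that direct images stay coherent.

\begin{lemma}\label{lem:affine}
Let a linear algebraic group $H$ act on a quasi-affine scheme $T$ of finite type. There are a homomorphism $G\to H$ of linear algebraic groups, an affine $G$-scheme $T'$ of finite type, and an equivariant map $T'\to T$ such that $[T'/G]\to[T/H]$ is a vector gerbe.
\end{lemma}

\begin{proof}
The scheme $T$ is open in $\Spec A$, where $A=\HH^0(T,\OO_T)$, and the radical ideal of its complement is $H$-stable. Since $T$ is quasi-compact, this ideal contains a finite-dimensional subrepresentation $E$ with no common zero on $T$. Set
\[
T'=\{(t,\lambda)\in\Spec A\times E\mid\lambda(t)=1\}.
\]
This scheme is affine and lies over $T$. It is a torsor over $T$ under the vector bundle $K_1=\ker(E\otimes\OO_T\to\OO_T)$. The Koszul differential $\bigwedge^2E\otimes\OO_T\to K_1$ is an equivariant surjection, and its kernel $K_2$ is a vector bundle. Through this surjection, the group $G=(\bigwedge^2E)\rtimes H$ acts on $T'$. The pullback of $[T'/G]\to[T/H]$ to $T$ is $[T'/\bigwedge^2E]\to T$. Wherever $T'\to T$ has a section, this is the classifying stack of $K_2$.
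\end{proof}

The following remark gathers what we need about square-zero extensions. For their construction see \cite[\S7.4]{HA} and \cite[Chapter~1]{GR}.

\begin{rem}\label{rem:sqz}
Let $W\to X\times BG$ be a morphism of stacks with $W$ affine over $BG$, and let $\cL$ be the line bundle on $W$ attached to a character of $G$. A morphism
\[
\delta\colon\LL_{W/X\times BG}\to\Sigma^2\cL^\vee
\]
determines a square-zero extension $\iota\colon W\to W'$ over $X\times BG$, with an exact triangle
\begin{equation}\label{eq:cone}
\OO_{W'}\to\iota_*\OO_W\to\Sigma^2\iota_*\cL^\vee\to .
\end{equation}
Thus $W'$ is affine over $BG$, is almost of finite type, and has the same classical truncation as $W$. The map $\delta$ factors through a map $\LL_{W/W'}\to\Sigma^2\cL^\vee$ that is surjective on $\HH^{-2}$.

This last map is an isomorphism. To see it, pull back along $\Spec k\to BG$, so that $W$ becomes the spectrum of a cofibrant commutative dg algebra $B$, and $\delta$ gives a derivation $\vartheta\colon B\to B$ of degree $2$. Then $W'$ becomes the spectrum of $B'=B\otimes_kk[\epsilon]$, with $|\epsilon|=-1$ and differential $d+\epsilon\vartheta$. We have $B\simeq B'\otimes_{k[\epsilon]}k$, and $k[\epsilon]$ is the free commutative dg algebra on $\epsilon$. Hence $\LL_{B/B'}\simeq\Sigma^2B$, and an endomorphism of $\Sigma^2B$ that is surjective on $\HH^{-2}$ is invertible. For $\cB=BG$ and for $\cB=X\times BG$ we therefore have an exact triangle
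\begin{equation}\label{eq:cot}
\iota^*\LL_{W'/\cB}\to\LL_{W/\cB}\to\Sigma^2\cL^\vee\to
\end{equation}
whose second map is induced by $\delta$.
\end{rem}

We can now build a tower modeled on the one in \cite[Theorem~3.4]{DFG}. The triangle \eqref{eq:cone} plays the part of the triangle that reduces complexity. We use the same letter for a vector bundle and its pullbacks.

\begin{theorem}\label{thm:tower}
Let $Z$ be a stratum of $X$, and let $Z'\to Z$ be a projective morphism with $Z'$ smooth over $k$. Let
\[
0=N_0\subset N_1\subset\dots\subset N_m\subseteq N
\]
be subbundles on $Z'$, with $N_i$ of rank $i$. For every $n\in[0,m]$ there are a linear algebraic group $G_n$, a quasi-smooth stack $W_n$, and a morphism $(f_n,q_n)\colon W_n\to X\times BG_n$ such that
\begin{enumerate}
\item $q_n$ is affine.
\item $(f_n)_\cl$ is a composite of vector gerbes $(W_n)_\cl\to\cdots\to Z'$, followed by $Z'\to Z\subseteq X_\cl$.
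\item On $(W_n)_\cl$, each $N_i/N_{i-1}$ is the line bundle attached to a character of $G_n$.
\item The map $\Ob_{W_n}\to N$ induced by $f_n$ has image $N_n$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first construct $W_0$. The map $Z\to B\GL_r$, a relatively ample line bundle on $Z'$, and the line bundles $N_i/N_{i-1}$ define a morphism $Z'\to BH$, where $H=\GL_r\times\mathbb G_m^{m+1}$. This morphism is quasi-affine. Indeed, a line bundle that is relatively ample over a quasi-affine scheme is ample, the $\mathbb G_m$-torsor of an ample line bundle is quasi-affine, and the remaining torsors are affine over it. Lemma~\ref{lem:affine} gives a vector gerbe $W_0=[T'/G_0]\to Z'$ satisfying (1)--(3). It satisfies (4) because $W_0$ is smooth, so that $\Ob_{W_0}=0$.

Suppose that $W=W_n$ and $G=G_n$ have been constructed, with $n<m$. Put $\TT=\TT_{W/X\times BG}$ and consider the exact triangle
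\[
\TT\to\TT_{W/BG}\to f_n^*\TT_X\to .
\]
The second and third terms are perfect and have no cohomology above degree $1$. Their cohomology sheaves in degree $1$ are $\Ob_W$ and $N$. Hence $\TT$ is perfect, has no cohomology above degree $2$, and by (4) the connecting map gives
\[
\HH^2(\TT)\cong N/N_n .
\]
By (3), there is a character of $G$ whose line bundle $\cL$ on $W$ restricts to $N_{n+1}/N_n$ on $W_\cl$. Set
\[
\cE=(q_n)_*(\Sigma^2\TT\otimes\cL^\vee).
\]
This complex is bounded, since $q_n$ is affine and $\OO_W$ is bounded. The inclusion $N_{n+1}/N_n\subseteq N/N_n$ is an invariant vector $s\in\HH^0(\cE)$.

Let $G_{n+1}\to G$ be the extension that Lemma~\ref{lem:lift} provides for $s$. Replace $G$ by $G_{n+1}$, and $W$ by $W\times_{BG}BG_{n+1}$. Since $BG_{n+1}\to BG$ is a vector gerbe, properties (1)--(4) are preserved. The complexes $\TT$ and $\cE$ are replaced by their pullbacks, so no new obstruction arises; this is the reason for working relative to $BG$. We obtain a morphism
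\[
\eta\colon\Sigma^{-2}\cL\to\TT
\]
that induces the inclusion $N_{n+1}/N_n\subseteq N/N_n$ on $\HH^2$.

Let $\iota\colon W\to W_{n+1}$ be the square-zero extension determined by the dual of $\eta$. Properties (1)--(3) hold for $W_{n+1}$ by Remark~\ref{rem:sqz}.

Take $\cB=BG$ in \eqref{eq:cot}. It shows that $\iota^*\LL_{W_{n+1}/BG}$ is an extension of $\LL_{W/BG}$ by $\Sigma\cL^\vee$, so it is perfect of Tor-amplitude $[-1,0]$. For an almost perfect complex this condition is tested on the fibers at points, and $\iota$ is an isomorphism on classical truncations. Thus $W_{n+1}$ is quasi-smooth.

Finally, take $\cB=X\times BG$ and dualize, to get an exact triangle
\[
\Sigma^{-2}\cL\xrightarrow{\ \eta\ }\TT\to\iota^*\TT_{W_{n+1}/X\times BG}\to .
\]
Its second map commutes with the connecting maps from $\Sigma^{-1}f_n^*\TT_X$. So the connecting map $N\to\HH^2(\TT_{W_{n+1}/X\times BG})$ has kernel $N_{n+1}$. This kernel is the image of $\Ob_{W_{n+1}}$, which proves (4).
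\end{proof}

The generators will be direct images of vector bundles from the top of the tower.

\begin{proposition}\label{prop:gens}
In the situation of Theorem~\ref{thm:tower}, write $W,G,f,q$ for $W_m,G_m,f_m,q_m$. For a finite-dimensional representation $V$ of $G$, set $M_V=f_*q^*V$. Then
\begin{enumerate}
\item $M_V\in\Coh(X)$.
\item $\bigcup_V\ssupp M_V$ is the image in $\Sing X$ of the subbundle $N_m^\perp\subseteq N^\vee$ on $Z'$.
\item If $\cF\in\IndCoh(X)$ satisfies $\RHom(M_V,\cF)=0$ for all $V$, then $\sHom(M_V,\cF)=0$ for all $V$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The complex $q^*V$ is a finite extension of shifts of coherent sheaves on $W_\cl$. By Theorem~\ref{thm:tower}(2), the map $f_\cl$ is a composite of vector gerbes and a projective morphism, and direct image along each of these preserves $\Coh$.

(2) Fix a chart $S$ and a point $(z,y)$ of $\Sing S$ with values in an algebraically closed field $\kappa$. We may assume that $z$ lies over $Z$, since otherwise it belongs to neither set. A subscript $\kappa$ denotes extension of scalars. Consider the derived hypersurface
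\[
S_y=\Spec Q_\kappa[\xi],\qquad d\xi=\textstyle\sum y_ia_i,
\]
with the map $S_\kappa\to S_y$ given by $\xi\mapsto\sum y_i\xi_i$. Let $P$ be the fiber of this map over $z$, and $p\colon P\to X$ the induced map. Then $P$ is affine and $P_\cl=\Spec\kappa$. For $M\in\Coh(X)$ we have
\[
p^*M\cong(M|_S\otimes_Q\kappa)\otimes_{\kappa[\xi]}\kappa .
\]
By \ref{S5}, the point $(z,y)$ lies in $\ssupp M$ exactly when $p^*M$ is unbounded.

The map $\Spec\kappa\to Z$ is affine, so $W\times_XP$ is affine over $BG$. Write $W\times_XP=[\Spec D/G]$, where $D$ is a dg algebra almost of finite type over $\kappa$. Base change gives
\begin{equation}\label{eq:bc}
p^*M_V\cong\RG(BG,D\otimes V).
\end{equation}
Now $\Spec D$ is the fiber over $z$ of a map $\widetilde W\to S_y$, where $\widetilde W$ is the $G$-torsor over $W\times_XS_\kappa$ defined by $q$. Both $\widetilde W$ and $S_y$ have cotangent complexes over $\kappa$ of Tor-amplitude $[-1,0]$, and $\widetilde W$ is smooth over $W_\kappa$. So $\LL_{D/\kappa}$ is perfect of Tor-amplitude $[-2,0]$. At a $\kappa$-point $w$ of $\Spec D$,
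\[
\HH^{-2}(\LL_{D/\kappa}|_w)=\ker\bigl(\HH^{-1}(\LL_{S_y/\kappa}|_z)\to\HH^{-1}(\LL_X|_z)\to\HH^{-1}(\LL_W|_w)\bigr).
\]
The first space in this composite is one-dimensional, and its generator maps to $y$. By Theorem~\ref{thm:tower}(4), the second map has kernel $N_m^\perp|_w$. Hence
\begin{equation}\label{eq:H2}
\HH^{-2}(\LL_{D/\kappa}|_w)\neq0\iff y\in N_m^\perp|_w .
\end{equation}
Since $W_\cl\to Z'$ is surjective and $\kappa$ is algebraically closed, $(z,y)$ is in the image of $N_m^\perp$ if and only if some $w$ satisfies \eqref{eq:H2}.

Suppose that no $w$ does. Then $D$ is quasi-smooth over $\kappa$, hence bounded. By \eqref{eq:bc} every $p^*M_V$ is bounded, so $(z,y)$ lies in no $\ssupp M_V$.

Suppose that some $w$ does. We claim that $D$ is unbounded. Choose a polynomial $\kappa$-algebra $Q'$ with a map $Q'\to D$ that is surjective on $\HH^0$, and put $D'=D\otimes_{Q'}\kappa$, using the point $w$. If $D$ were bounded, then $D'$ would be too. We have $\HH^0(D')=\kappa$, and $\LL_{D'/\kappa}\otimes_{D'}\kappa$ has cohomology only in degrees $-1$ and $-2$, the latter being nonzero. The minimal model of $D'$ is therefore free on generators of degrees $-1$ and $-2$, with at least one of degree $-2$. Its differential is decomposable, so it vanishes for degree reasons. The powers of a generator of degree $-2$ show that $D'$ is unbounded, and the claim follows.

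It remains to find a single $V$ with $p^*M_V$ unbounded. By \eqref{eq:cone}, the sheaf $\OO_W$ has cohomology in degrees $\geq-m$, and so does every $M_V$. Thus $M_V|_S\otimes_Q\kappa$ has cohomology in degrees $\geq-m-\dim Q$. The triangle $\Sigma\kappa\to\kappa[\xi]\to\kappa\to$ yields
\[
\Sigma p^*M_V\to M_V|_S\otimes_Q\kappa\to p^*M_V\to .
\]
If $p^*M_V$ is bounded and nonzero, with lowest cohomology in degree $i$, then $\HH^i(p^*M_V)$ injects into $\HH^{i-1}(M_V|_S\otimes_Q\kappa)$. So $i>-m-\dim Q$, a bound that does not depend on $V$. On the other hand, the regular representation $k[G]$ is the union of its finite-dimensional subrepresentations $V$, and \eqref{eq:bc} gives
\[
D\cong\RG(BG,D\otimes k[G])\cong\colim_V p^*M_V .
\]
If every $p^*M_V$ were bounded, then $D$ would be bounded. Hence $(z,y)\in\ssupp M_V$ for some $V$.

(3) The functor $f_*\colon\QCoh(W)\to\QCoh(X)$ preserves colimits, so it has a right adjoint $f^\times$. Let $\Psi\colon\IndCoh(X)\to\QCoh(W)$ be the extension of $f^\times|_{\Coh(X)}$ by filtered colimits. There is a natural isomorphism
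\begin{equation}\label{eq:psi}
f_*(q^*V^\vee\otimes\Psi\cF)\cong\sHom(M_V,\cF).
\end{equation}
For coherent $\cF$ it follows from adjunction and the projection formula, and it extends to all $\cF$ because both sides preserve filtered colimits. Taking global sections and using \eqref{eq:hom}, the hypothesis becomes $\RHom(V,q_*\Psi\cF)=0$ for all $V$. The representations $V$ generate $\QCoh(BG)$ and $q$ is affine, so $\Psi\cF=0$. Now apply \eqref{eq:psi} again.
\end{proof}

\begin{cor}\label{cor:stratum}
Let $Z$ be a stratum of $X$, and let $Y\subseteq(\Sing X)_Z$ be conical and closed. Then $\Coh_Y(X)$ generates $\IndCoh_Y(X)$, and every point of $Y$ lies in the singular support of an object of $\Coh_Y(X)$.
\end{cor}

\begin{proof}
Let $Y_0\subseteq Z$ be the intersection of $Y$ with the zero section. Let $Y_1$ be the closed set of lines contained in $Y$, inside the projective bundle of lines in $N^\vee$. Give both their reduced structures. On $Y_0$ put $N'=N$, and on $Y_1$ let $N'\subset N$ be the annihilator of the tautological line. Then $Y$ is the union of the images of the two bundles $N'^\perp$.

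In characteristic zero there is a resolution of singularities by a sequence of blow-ups that is functorial for smooth morphisms, and it therefore applies to stacks \cite{Te}. For each nonempty $Y_i$, take such a resolution, and let $Z'$ be the bundle of complete flags in $N'$ over it. Then $Z'$ is smooth, projective over $Z$, and maps onto $Y_i$. It carries a flag with $N_m=N'$.

Let $\cA$ be the set of all complexes $M_V$ obtained from these flags. By parts (1) and (2) of Proposition~\ref{prop:gens}, they are coherent and $\bigcup_{M\in\cA}\ssupp M=Y$. This proves the second assertion.

Let $\cF\in\IndCoh_Y(X)$ satisfy $\RHom(M,\cF)=0$ for all $M\in\cA$, and let $u\colon S\to X$ be a chart. By Proposition~\ref{prop:gens}(3) and \eqref{eq:hom}, we have $\RHom(u^*M,u^*\cF)=0$ for all $M\in\cA$. Lemma~\ref{lem:local} gives $\RHom(M',u^*\cF)=0$ for all $M'\in\Coh_{Y_S}(S)$. Since $u^*\cF$ is a colimit of such objects, it is zero. Thus $\cF=0$.
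\end{proof}

\section{Compact generation with prescribed singular support}

This section removes the assumption that $Y$ lies over a stratum. As in \cite{DFG}, we enlarge a good open locus by taking a cone, at the price of doubling the complex on the old locus.

\begin{lemma}\label{lem:extend}
Let $Y\subseteq\Sing X$ be conical and closed, and let $j\colon U\to X$ be open with complement $Z$. Assume that $\Coh_{Y_Z}(X)$ generates $\IndCoh_{Y_Z}(X)$. Then for every $P\in\Coh_{Y_U}(U)$ there is $C\in\Coh_Y(X)$ with
\[
j^*C\cong P\oplus\Sigma P .
\]
\end{lemma}

\begin{proof}
Write $j_*P$ as a filtered colimit of coherent complexes. Since $P\cong j^*j_*P$ is compact, it is a direct summand of $j^*M$ for some $M\in\Coh(X)$. Let $e$ be the corresponding idempotent of $j^*M$, and put $\cF=\Gamma_YM$. By \ref{S1}, the inclusion $P\to j^*M$ factors through $j^*\cF$. Hence $e$ is a composite
\[
j^*M\xrightarrow{\ e'\ }j^*\cF\to j^*M .
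\]

By \ref{S2} and the assumption, the fiber of $\cF\to j_*j^*\cF$ is a filtered colimit of objects $L_\alpha\in\Coh_{Y_Z}(X)$. Using the maps $L_\alpha\to\cF\to M$, set
\[
\cF_\alpha=\cone(L_\alpha\to\cF)\in\IndCoh_Y(X),\qquad M_\alpha=\cone(L_\alpha\to M)\in\Coh(X).
\]
Then $\colim\cF_\alpha\cong j_*j^*\cF$. As $M$ is compact, the map $M\to j_*j^*\cF$ adjoint to $e'$ factors through some $\cF_\alpha$. Let $\nu$ be the resulting composite $M\to\cF_\alpha\to M_\alpha$, and let $\pi\colon M\to M_\alpha$ be the canonical map. Define $C\in\Coh(X)$ by the exact triangle
\[
M\xrightarrow{\ \pi-\nu\ }M_\alpha\to C\to .
\]

In the Verdier quotient $\IndCoh(X)/\IndCoh_Y(X)$, the map $\pi$ is invertible because its cone is $\Sigma L_\alpha$, and $\nu$ is zero because it factors through $\cF_\alpha$. So $C$ vanishes in the quotient, and $C\in\Coh_Y(X)$ by \ref{S1}.

On $U$ we have $j^*L_\alpha=0$. Identifying $j^*M_\alpha$ with $j^*M$ through $\pi$, the map $j^*(\pi-\nu)$ becomes $1-e$. Its cone is $P\oplus\Sigma P$.
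\end{proof}

\begin{rem}\label{rem:strata}
For every nonempty closed subset $T$ of $X$ there is an open substack $X'\supseteq X\smallsetminus T$ such that $T\cap X'$ is a nonempty stratum of $X'$. Indeed, give $T$ its reduced structure. Since it has affine stabilizers, some nonempty open substack of $T$ has a quasi-affine morphism to some $B\GL_r$, by \cite[Proposition~2.6]{HR15}. By generic freeness, $\Ob_X$ is locally free of constant rank on a smaller nonempty open substack $Z$. Take $X'=(X\smallsetminus T)\cup Z$.
\end{rem}

\begin{theorem}\label{thm:main}
Let $X$ be a quasi-smooth QCA stack, and let $Y\subseteq\Sing X$ be a conical closed subset. Then $\IndCoh_Y(X)$ is compactly generated by $\Coh_Y(X)$; that is,
\[
\IndCoh_Y(X)=\Ind\bigl(\Coh_Y(X)\bigr).
\]
\end{theorem}

\begin{proof}
Coherent complexes are compact in $\IndCoh(X)$, so only generation has to be proved. Call an open substack $U$ \emph{good} if $\Coh_{Y_U}(U)$ generates $\IndCoh_{Y_U}(U)$. The empty substack is good and the underlying space of $X$ is Noetherian, so there is a maximal good $U$.

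Suppose that $U\neq X$. By Remark~\ref{rem:strata}, there is an open substack $X'\supsetneq U$ such that $Z=X'\smallsetminus U$ is a stratum of $X'$. We show that $X'$ is good, which is a contradiction. To ease notation, assume that $X'=X$, and let $j\colon U\to X$ be the inclusion.

Let $\cF\in\IndCoh_Y(X)$ satisfy $\RHom(M,\cF)=0$ for all $M\in\Coh_Y(X)$. By \ref{S2} there is an exact triangle
\[
\cF'\to\cF\to j_*j^*\cF\to
\]
with $\cF'\in\IndCoh_{Y_Z}(X)$. For $L\in\Coh_{Y_Z}(X)$ we have $j^*L=0$, and hence $\RHom(L,\cF')\cong\RHom(L,\cF)=0$. Corollary~\ref{cor:stratum} gives $\cF'=0$, so that $\cF\cong j_*j^*\cF$.

The same corollary verifies the assumption of Lemma~\ref{lem:extend}. Given $P\in\Coh_{Y_U}(U)$, choose $C$ as in that lemma. Then
\[
\RHom(P\oplus\Sigma P,j^*\cF)\cong\RHom(C,j_*j^*\cF)\cong\RHom(C,\cF)=0 .
\]
Since $U$ is good, $j^*\cF=0$, and therefore $\cF=0$.
\end{proof}

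This solves the problem of Arinkin and Gaitsgory. It also shows that the assumption of Lemma~\ref{lem:extend} always holds.

\begin{cor}\label{cor:extend}
Let $U\subseteq X$ be open and $P\in\Coh_{Y_U}(U)$. Then $P\oplus\Sigma P$ is the restriction of a coherent complex on $X$ with singular support in $Y$. \qed
\end{cor}

The quotients in the next statement are the Donaldson--Thomas categories of \cite{Toda}.

\begin{cor}
There is an equivalence
\[
\IndCoh(X)/\IndCoh_Y(X)\simeq\Ind\bigl(\Coh(X)/\Coh_Y(X)\bigr).
\]
\end{cor}

\begin{proof}
By \cite[Theorem~2.1]{Ne}, the quotient of a compactly generated category by a localizing subcategory generated by compact objects is compactly generated. Its compact objects form the idempotent completion of the quotient of the categories of compact objects. Theorem~\ref{thm:main} allows us to apply this to $\IndCoh_Y(X)\subseteq\IndCoh(X)$.
\end{proof}

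\section{Singular supports and thick subcategories}

We now determine which sets occur as singular supports, and what the singular support says about a coherent complex.

\begin{theorem}\label{thm:realize}
Every conical closed subset $Y\subseteq\Sing X$ is the singular support of some $M\in\Coh(X)$.
\end{theorem}

\begin{proof}
Let $y$ be a generic point of $Y$, and let $x$ be its image in $X$. Apply Remark~\ref{rem:strata} to the closure of $x$. We get an open substack $U$ and a stratum $Z$ of $U$ that contains $x$. By Corollary~\ref{cor:stratum} there is $P\in\Coh_{Y_Z}(U)$ with $y\in\ssupp P$. By Corollary~\ref{cor:extend} there is then $C_y\in\Coh_Y(X)$ with $y\in\ssupp C_y$. Take for $M$ the direct sum of the $C_y$ over the finitely many generic points of $Y$.
\end{proof}

A \emph{thick submodule} of $\Coh(X)$ is a thick subcategory that is stable under tensoring with perfect complexes.

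\begin{theorem}\label{thm:classify}
The assignments
\[
\cA\mapsto\bigcup_{M\in\cA}\ssupp M\qquad\text{and}\qquad\Upsilon\mapsto\{M\in\Coh(X)\mid\ssupp M\subseteq\Upsilon\}
\]
are mutually inverse bijections between the thick submodules $\cA$ of $\Coh(X)$ and the unions $\Upsilon$ of conical closed subsets of $\Sing X$.
\end{theorem}

\begin{proof}
The category attached to $\Upsilon$ is a directed union of categories $\Coh_Y(X)$, so it is a thick submodule by \ref{S1}. By Theorem~\ref{thm:realize}, the singular supports of its objects cover $\Upsilon$.

Conversely, let $\cA$ be a thick submodule, and let $M'\in\Coh(X)$ satisfy $\ssupp M'\subseteq\bigcup_{M\in\cA}\ssupp M$. We must show that $M'\in\cA$. Let $\cF\in\IndCoh(X)$ satisfy $\RHom(M,\cF)=0$ for all $M\in\cA$. For such $M$ and every perfect complex $P$,
\[
\RHom(P,\sHom(M,\cF))\cong\RHom(P\otimes M,\cF)=0 .
\]
Perfect complexes generate $\QCoh(X)$, by \ref{S3} and Theorem~\ref{thm:main}. So $\sHom(M,\cF)=0$ for all $M\in\cA$. Applying Lemma~\ref{lem:local} on each chart gives $\sHom(M',\cF)=0$, and then $\RHom(M',\cF)=0$ by \eqref{eq:hom}.

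As this holds for every such $\cF$, the object $M'$ lies in the localizing subcategory generated by the compact objects in $\cA$. A compact object of that subcategory lies in the thick subcategory generated by $\cA$, by \cite[Lemma~2.2]{Ne}. Hence $M'\in\cA$.
\end{proof}

We deduce a version for stacks of the virtual smallness theorem in \cite{Bergh}, with the control of supports obtained over rings in \cite{DFG}.

\begin{cor}
The thick submodule generated by any $M\in\Coh(X)$ contains a perfect complex with the same support as $M$.
\end{cor}

\begin{proof}
By \ref{S5}, the intersection $Y$ of $\ssupp M$ with the zero section is the support of $M$. Theorem~\ref{thm:realize} gives $P\in\Coh(X)$ with $\ssupp P=Y$. It has the same support as $M$ and is perfect by \ref{S3}. It lies in the thick submodule generated by $M$ by Theorem~\ref{thm:classify}.
\end{proof}

The affineness of the stabilizers enters both in Remark~\ref{rem:strata} and in the compactness of coherent complexes.

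\begin{question}
Is $\IndCoh_Y(X)$ still compactly generated if $X$ is quasi-smooth, quasi-compact and quasi-separated, but its stabilizers are not affine?
\end{question}

\begin{thebibliography}{99}

\bibitem{AG} D. Arinkin and D. Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. (N.S.) \textbf{21} (2015), 1--199.

\bibitem{AB} L. L. Avramov and R.-O. Buchweitz, \emph{Support varieties and cohomology over complete intersections}, Invent. Math. \textbf{142} (2000), 285--318.

\bibitem{AI} L. L. Avramov and S. B. Iyengar, \emph{Constructing modules with prescribed cohomological support}, Illinois J. Math. \textbf{51} (2007), 1--20.

\bibitem{BFN} D. Ben-Zvi, J. Francis, and D. Nadler, \emph{Integral transforms and Drinfeld centers in derived algebraic geometry}, J. Amer. Math. Soc. \textbf{23} (2010), 909--966.

\bibitem{Bergh} P. A. Bergh, \emph{On complexes of finite complete intersection dimension}, Homology Homotopy Appl. \textbf{11} (2009), 49--54.

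\bibitem{CI} J. F. Carlson and S. B. Iyengar, \emph{Thick subcategories of the bounded derived category of a finite group}, Trans. Amer. Math. Soc. \textbf{367} (2015), 2703--2717.

\bibitem{DFG} S. Dey, L. Ferraro, and M. Gheibi, \emph{Complete intersection and quasi-homological dimensions}, arXiv:2609.26686 (2026).

\bibitem{DG} V. Drinfeld and D. Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. \textbf{23} (2013), 149--294.

\bibitem{Ef} A. I. Efimov, \emph{K-theory and localizing invariants of large categories}, arXiv:2405.12169 (2024).

\bibitem{GR} D. Gaitsgory and N. Rozenblyum, \emph{A study in derived algebraic geometry, Vol.~II}, Math. Surveys Monogr. 221, Amer. Math. Soc., 2017.

\bibitem{HR15} J. Hall and D. Rydh, \emph{Algebraic groups and compact generation of their derived categories of representations}, Indiana Univ. Math. J. \textbf{64} (2015), 1903--1923.

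\bibitem{HR17} J. Hall and D. Rydh, \emph{Perfect complexes on algebraic stacks}, Compos. Math. \textbf{153} (2017), 2318--2367.

\bibitem{Jo} J.-P. Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en K-th\'eorie alg\'ebrique}, Algebraic K-theory~I, Lecture Notes in Math. 341, Springer, 1973, 293--316.

\bibitem{LP} J. Liu and J. Pollitz, \emph{Duality and symmetry of complexity over complete intersections via exterior homology}, Proc. Amer. Math. Soc. \textbf{149} (2021), 619--631.

\bibitem{LV} W. Lowen and M. Van den Bergh, \emph{On compact generation of deformed schemes}, Adv. Math. \textbf{244} (2013), 441--464.

\bibitem{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem{Ne} A. Neeman, \emph{The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{25} (1992), 547--566.

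\bibitem{Pol} J. Pollitz, \emph{Cohomological supports over derived complete intersections and local rings}, Math. Z. \textbf{299} (2021), 2063--2101.

\bibitem{St} G. Stevenson, \emph{Subcategories of singularity categories via tensor actions}, Compos. Math. \textbf{150} (2014), 229--272.

\bibitem{Te} M. Temkin, \emph{Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case}, Duke Math. J. \textbf{161} (2012), 2207--2254.

\bibitem{TT} R. W. Thomason and T. Trobaugh, \emph{Higher algebraic K-theory of schemes and of derived categories}, The Grothendieck Festschrift, Vol.~III, Birkh\"auser, 1990, 247--435.

\bibitem{Toda} Y. Toda, \emph{Categorical Donaldson--Thomas theory for local surfaces}, Lecture Notes in Math. 2350, Springer, 2024.

\end{thebibliography}
\end{document}
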